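\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[FRSB for every mixed $p$-spin Ising model]{Full Replica Symmetry Breaking for Every Mixed $p$-Spin Ising Model at Low Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every mixed $p$-spin Ising model, in every external field, has full replica symmetry breaking at all sufficiently low temperatures and at zero temperature. Near overlap one, the support of the Parisi measure is an interval ending in an atom, and the density on this interval is of order $\beta^{-1}(1-q)^{-3/2}$. In zero field we also show that the whole support is an interval, at every temperature, for a class of mixtures that contains a neighborhood of the Sherrington--Kirkpatrick model.
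\end{abstract}

\maketitle

\section{Introduction and main results}

A mean field spin glass has full replica symmetry breaking (FRSB) when the support of its Parisi measure contains a nondegenerate interval. Zhou \cite{Z} gave the first Ising example, the Sherrington--Kirkpatrick (SK) model just below its critical temperature. The same paper records the conjecture that \emph{every} Ising spin glass is FRSB once the temperature is low enough. Since then the conjecture has been confirmed for the SK model \cite{L,Lh} and for the pure $p$-spin models in zero field \cite{Z2}.

Here we prove the conjecture for all mixtures and all external fields. We also determine the Parisi measure near the top of its support, up to absolute multiplicative constants.

\subsection{Background: mixed $p$-spin models and the Parisi formula}

A \emph{mixture} is a nonzero series $\xi(q)=\sum_{p\ge2}c_p^2q^p$ with $\sum_p2^pc_p^2<\infty$. Let $H_n$ be the centered Gaussian field on $\{-1,1\}^n$ with covariance $n\xi(\sigma\cdot\sigma'/n)$. The SK model is $\xi(q)=q^2$. Fix an inverse temperature $\beta>0$ and a field $h\in\R$.

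We use $t=\xi'(q)\in[0,T]$, where $T=\xi'(1)$, as the time variable. \emph{The letters $q$ and $t$ are always related in this way.} For a probability measure $\mu$ on $[0,1]$, define the left-continuous functions
\[
\alpha(q)=\mu([0,q)),\qquad m(t)=\beta\alpha(q),
\]
and let $\Phi$ solve the Parisi PDE
\begin{equation}\label{pde}
\Phi_t+\tfrac12\big(\Phi_{xx}+m(t)\Phi_x^2\big)=0,\qquad \Phi(T,x)=\beta^{-1}\log(2\cosh\beta x).
\end{equation}
In this normalization the Parisi formula \cite{Parisi,Tal,Pan} reads
\[
\lim_{n\to\infty}\frac1{\beta n}\log\sum_\sigma e^{\beta(H_n(\sigma)+h\sum_i\sigma_i)}=\min_\mu\cP(\mu),\qquad
\cP(\mu)=\Phi(0,h)-\frac\beta2\int_0^1q\,\xi''(q)\alpha(q)\,dq .
\]
The minimizer is unique \cite{ACu}. It is the \emph{Parisi measure} $\mu_\beta$, and we put $q_\beta=\max\supp\mu_\beta$.

At zero temperature, the role of $\beta\alpha$ is taken by a nondecreasing right-continuous function $\gamma$ on $[0,1)$, the unique minimizer of the ground state functional \cite{ACg,CHL}. We need only the fact that $\beta\mu_\beta\to d\gamma$ vaguely on $[0,1)$ as $\beta\to\infty$ \cite[proof of Theorem 2]{ACZ}.

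\subsection{Main results}

We write $a\lesssim b$ if $a\le Kb$ for an \emph{absolute} constant $K$, independent of $\xi$, $\beta$ and $h$. We write $a\asymp b$ if $a\lesssim b\lesssim a$.

\begin{theorem}\label{main}
Let $\xi$ be any mixture and let $h_0\ge0$. There are $q_*\in(0,1)$ and $\beta_*<\infty$, depending only on $\xi$ and $h_0$, such that for all $\beta\ge\beta_*$ and $|h|\le h_0$,
\[
q_\beta>q_*\qquad\text{and}\qquad \supp\mu_\beta\cap[q_*,1]=[q_*,q_\beta].
\]
The distribution function $\alpha$ of $\mu_\beta$ is smooth on $(q_*,q_\beta)$, and for $q$ in this interval
\begin{equation}\label{laws}
\beta\alpha(q)\asymp\frac{(1-q)^{-1/2}}{\sqrt{\xi''(1)}},\qquad
\beta\alpha'(q)\asymp\frac{(1-q)^{-3/2}}{\sqrt{\xi''(1)}} .
\end{equation}
At the endpoint, with $o(1)\to0$ as $\beta\to\infty$,
\begin{equation}\label{edge}
1-q_\beta\asymp\frac1{\beta^2\xi''(1)},\qquad \sqrt2-1-o(1)\le\mu_\beta(\{q_\beta\})\le\frac12+o(1).
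\end{equation}
\end{theorem}

Under a condition on the mixture we obtain the entire phase diagram in zero field.

\begin{theorem}\label{all}
There is an absolute constant $\varepsilon>0$ with the following property. Let $h=0$ and $\xi''(0)>0$, and assume that
\[
\text{\rm(a)}\ \ 1/\xi''\text{ is concave on }[0,1],\qquad\text{or}\qquad\text{\rm(b)}\ \ \xi'''\le\varepsilon\,\xi''\text{ on }[0,1].
\]
If $\beta^2\xi''(0)\le1$, then $\mu_\beta=\delta_0$. If $\beta^2\xi''(0)>1$, then $q_\beta>0$ and $\supp\mu_\beta=[0,q_\beta]$. In the latter case $\mu_\beta$ has a smooth and strictly positive density on $(0,q_\beta)$, it has an atom at $q_\beta$, and $\mu_\beta(\{0\})=\xi'''(0)/(2\beta\xi''(0)^{3/2})$.
\end{theorem}

For instance, (a) holds for $\xi(q)=q^2+aq^p$ when $p\ge4$ and $0\le a\le \frac{2(p-3)}{p(p-1)^2}$. Both theorems have a counterpart at zero temperature.

\begin{corollary}\label{zero}
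For every mixture and every field, $\gamma$ is locally Lipschitz on $(q_*,1)$, and \eqref{laws} holds almost everywhere on this interval with $\gamma$ in place of $\beta\alpha$. In particular, $\supp d\gamma\supseteq[q_*,1)$. Under the hypotheses of Theorem \ref{all}, $\gamma$ is strictly increasing on $[0,1)$.
\end{corollary}

\subsection{Earlier related works}

Auffinger and Chen \cite{AC} showed that, in zero field, the support contains the origin and the measure has a smooth density on any open interval in its support. For an arbitrary mixture, the closest result to Theorem \ref{main} is due to Auffinger, Chen and Zeng \cite{ACZ}: the support of $d\gamma$ is infinite, and so the number of points in $\supp\mu_\beta$ tends to infinity with $\beta$. That result leaves open whether the support is finite at every positive temperature.

For the SK model in zero field, Zhou \cite{Z} proved that $\supp\mu_\beta=[0,q_\beta]$ when $\beta$ is slightly larger than $1/\sqrt2$. Lopatto \cite{L} extended this to all $\beta>1/\sqrt2$ and showed that $\mu_\beta(\{q_\beta\})>\sqrt2-1$. He then treated the SK model with a field \cite{Lh}. H.-B.~Chen \cite{HBC} proved, for the zero-field SK model, that $1-q_\beta\asymp\beta^{-2}$ and $\supp d\gamma=[0,1)$; see also \cite{OAI}. For the pure $p$-spin models in zero field, Zhou \cite{Z2} established the Gardner transition to a phase with support $\{0\}\cup[q,q']$. Aronow and Lopatto \cite{AL} constructed mixed models with any prescribed finite number of steps of symmetry breaking.

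To our knowledge, FRSB was not previously known for any Ising mixture with two or more terms, nor for any model other than SK in a field. The power laws \eqref{laws} and the upper bound on the atom in \eqref{edge} appear to be new even for the SK model.

\subsection{More discussion about the FRSB phase}

Theorem \ref{main} cannot be strengthened to say that the whole support is an interval, because the pure $p$-spin models have a gap next to the origin. What it shows is that the top of the support looks the same in all models. The exponents in \eqref{laws} are those predicted for the SK model in the physics literature \cite{VTP,Pankov}. The numerical value of the limiting atom in that model is $0.452\pm0.005$ \cite{CR}, while \eqref{edge} gives the range $[0.414,0.5]$. We do not prove that the atom or the ratios in \eqref{laws} converge.

The last assertion of Corollary \ref{zero} is the ``no overlap gap'' assumption of El Alaoui, Montanari and Sellke \cite[Assumption 2]{AMS}. Their algorithm therefore finds near ground states for the mixtures of Theorem \ref{all}. Condition (a) resembles the concavity of $(\xi'')^{-1/2}$, which is used for the same purpose in spherical models \cite[Example 4]{AC}.

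\subsection{Proof ideas}

As in \cite{Z}, we work with the function $\Gamma$ that satisfies $\Gamma(q)=q$ and $\Gamma'(q)\le1$ on the support. A gap in the support forces $\Gamma'$ to have an interior maximum. Now $\Gamma'(q)=\xi''(q)\chi(t)$, where $\chi$ is the mean square of $\Phi_{xx}$ along a diffusion. For the SK model $\xi''$ is constant, and Lopatto \cite{L} excludes gaps by showing that $\chi''>0$ wherever $\chi'=0$. Our proof is built on two of his ideas: a set of shape inequalities for the Parisi PDE and for the law of the diffusion, and a covariance formula for $(\log\chi)''$. We reprove what we use.

For any other mixture, the maximum of $\Gamma'$ occurs where $\chi'<0$. There the formula in \cite{L} contains a negative term. Moreover, positivity of $(\log\chi)''$ would not suffice, since it competes with the curvature of $\log\xi''$. The new steps are the following.

First, in zero field $\chi$ is strictly \emph{log-convex} on every gap of every measure, with an explicit lower bound (Theorem \ref{convex}). The negative term is absorbed into a perfect square by means of a covariance inequality (Lemma \ref{cov}).

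Second, the relevant quantities are governed by a single scale, $\kappa=\Phi_{xx}(t,0)$, which is large near $q=1$ (Theorem \ref{scale}). At a maximum of $\Gamma'$ in that region, $(\log\chi)''$ is of order $\kappa^4$. The mixture contributes only $O(1)$. The field, which destroys some of the shape inequalities, contributes only $O(\kappa^3)$. So there are no gaps near $q=1$, and a separate estimate shows that a long gap cannot end there.

\section{Proofs of the main results}

\subsection{Properties of Parisi measures}

Let $\mu$ be any probability measure on $[0,1]$, and put $B=\Phi_x$ and $C=\Phi_{xx}$. We use the following standard facts \cite{AC,ACu,JT1}. The function $\Phi$ is even in $x$, with $|B|<1$ and $C>0$. Its $x$-derivatives $\Phi^{(r)}$, $r\ge1$, are continuous and bounded uniformly in $\mu$. Under weak convergence of $\mu$, the functions $\Phi$ and $\Phi^{(r)}$ converge uniformly. Comparison with affine solutions of \eqref{pde} gives
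\begin{equation}\label{lower}
\Phi(t,x)\ge|x|+\frac12\int_t^Tm(s)\,ds .
\end{equation}

Let $dX_t=m(t)B(t,X_t)\,dt+dW_t$ with $X_0=h$, where $W$ is a Brownian motion. Set
\[
\Gamma(q)=\E B(t,X_t)^2,\qquad \chi(t)=\E C(t,X_t)^2,\qquad \ell(t)=\log\xi''(q),\qquad \kappa=\kappa(t)=C(t,0).
\]
Differentiating \eqref{pde} shows that $L=\partial_t+\frac12\partial_x^2+mB\partial_x$ satisfies
\begin{equation}\label{ito}
L\Phi^{(r)}=-\frac m2\sum_{i=1}^{r-1}\binom ri\Phi^{(i+1)}\Phi^{(r-i+1)} .
\end{equation}
In particular, $LB=0$, $LC=-mC^2$ and $LC_x=-3mCC_x$. By It\^o's formula, $\Gamma'(q)=\xi''(q)\chi(t)$. Call the expectation of a polynomial in the variables $\Phi^{(r)}(t,X_t)$, $r\ge1$, a \emph{moment}. Every moment is Lipschitz in $t$, and its derivative is almost everywhere of the form $e_0+me_1$ for two other moments $e_0,e_1$.

\begin{theorem}[{\cite[Theorems 1 and 5]{AC}, \cite[Proposition 1.1]{JT2}}]\label{crit}
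If $\mu=\mu_\beta$, then $\Gamma(q)=q$ and $\Gamma'(q)\le1$ for every $q\in\supp\mu$. If also $h=0$, then $0\in\supp\mu$.
\end{theorem}

Since $\Gamma(1)<1$, it follows that $q_\beta<1$. To express the derivatives of $\chi$, define
\[
z=-\frac{C_x}{2C},\qquad M=mC,\qquad k=z-mB,\qquad j=k_x=z_x-M,
\]
\[
\varphi=4z^2-2M,\qquad Q=(4z^2-2z_x)^2-48Mz^2+6M^2 .
\]
Thus $C^2\varphi=C_x^2-2mC^3$ and $C^2Q=C_{xx}^2-12mCC_x^2+6m^2C^4$. Let
\[
\av f_h=\frac{\E[(C^2f)(t,X_t)]}{\chi(t)},\qquad \lambda_h=\av\varphi_h,\qquad \Lambda_h=\av Q_h-\lambda_h^2 .
\]
The subscript $0$ always refers to the \emph{same} $\mu$, with the diffusion started at $0$. It\^o's formula and \eqref{ito} give
\begin{equation}\label{der}
(\log\chi)'=\lambda_h\quad\text{a.e.},\qquad\qquad \lambda_h'=\Lambda_h-2m'\av C_h\quad\text{on intervals where $m$ is $C^1$}.
\end{equation}
By a \emph{gap} we mean a nonempty interval $(a,b)$ that is disjoint from $\supp\mu$ and has $a,b\in\supp\mu$.

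\begin{lemma}\label{opt}
Let $\mu=\mu_\beta$.
\begin{enumerate}
\item Every gap $(a,b)$ contains a point $q$ at which $\Gamma\ge a$, $\Gamma'\ge1$, $\lambda_h=-\ell'$ and $\Lambda_h+\ell''\le0$.
\item If $a<b$ and $[a,b]\subseteq\supp\mu$, then $\Gamma'=1$ and $\lambda_h=-\ell'$ for $q\in(a,b]$. On $(a,b)$ the function $\alpha$ is smooth, and $2m'\av C_h=\Lambda_h+\ell''$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{crit}, $\Gamma'$ has mean $1$ on $[a,b]$ and is at most $1$ at both ends. So it attains its maximum, which is at least $1$, at an interior point. Apply \eqref{der} to $\log\Gamma'(q)=\log\chi(t)+\ell(t)$ at that point, noting that $m$ is constant on the gap and $\Gamma$ is increasing.

(2) Here $\log\chi+\ell=0$, so $\lambda_h=-\ell'$ almost everywhere. Equivalently,
\begin{equation}\label{quot}
m=\frac{\E C_x^2+\ell'\,\E C^2}{2\,\E C^3}.
\end{equation}
The right side is continuous and $m$ is left-continuous, so \eqref{quot} holds for all $q\in(a,b]$. If $m$ is $C^r$, then all moments are $C^{r+1}$, and hence so is $m$. The last identity follows from \eqref{der}.
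\end{proof}

Let $dm$ be the image of $\beta\mu$ under $\xi'$. By Girsanov's theorem and \eqref{pde}, for $t>0$ the density of $X_t$ is
\begin{equation}\label{dens}
\rho^h(t,x)=\frac{e^{-(x-h)^2/2t}}{\sqrt{2\pi t}}\;\E\exp\int_{[0,t)}\big(\Phi(t,x)-\Phi(s,Y_s)\big)\,dm(s),
\end{equation}
where $Y$ is a Brownian bridge from $h$ to $x$ in time $t$. Define
\[
N^h=mB-\partial_x\log\rho^h,\qquad N=N^0,\qquad A=N+k .
\]
The functions $B,z,k,N,A$ are odd in $x$, and $C,M,j,\varphi,Q$ are even. The next three statements hold for every $\mu$ and every $t\in(0,T]$. They are proved in \S\ref{keyproofs} and \S\ref{lemproofs}.

\begin{lemma}\label{shape}
The functions $z$ and $N^h-x/t$, and all their $x$-derivatives, are bounded in $x$. For $x\ge0$,
\begin{gather}
j\ge0,\qquad z\ge k\ge0,\qquad -2zj\le j_x\le zj,\label{back}\\
N_x\ge1/t,\qquad N_{xx}\le0,\qquad x/t\le N\le mB+x/t.\label{forw}
\end{gather}
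Moreover, $|N^h-N|\le|h|/t$ on $\R$.
\end{lemma}

Most of this lemma is due to Lopatto \cite[(S1)--(S5)]{L}. Inequalities of the type $j_x\ge-2zj$, written in the variable $B$, go back to earlier versions of \cite{L}; see also \cite{HBC}. The next two theorems are our main tools.

\begin{theorem}\label{convex}
We have $\Lambda_0\ge\frac16\big\langle(3j-2zN)^2+jkA\big\rangle_0$.
\end{theorem}

\begin{theorem}\label{scale}
There is an absolute constant $\varepsilon_0\in(0,\frac12)$ such that the following hold.
\begin{enumerate}
\item We have $C\le\kappa$, $\ \chi\le4\kappa^2(1-\Gamma)$, and $\Lambda_0\gtrsim\kappa^4\min\{1,(\kappa^2t)^{-3}\}$.
\item If $\kappa^2t\ge1$ and $|h|\le\varepsilon_0\kappa t$, then
\[
\chi\asymp\kappa^2(1-\Gamma),\qquad \av C_h\asymp\kappa,\qquad \av{|x|}_0\lesssim1/\kappa,\qquad |\lambda_h-\lambda_0|\lesssim\kappa|h|/t.
\]
\item If in addition $|\lambda_h|\le\varepsilon_0\kappa^2$, then $m\asymp\kappa$ and $\Lambda_h\asymp\kappa^4$.
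\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{main}}

Let $\mu=\mu_\beta$, $\beta\ge1$ and $|h|\le h_0$. In this subsection, $c$ and $K$ denote positive constants that depend only on $\xi$ and $h_0$.

For $q\ge\frac12$ we have $t\ge c$ and $|\ell'|+|\ell''|\le K$. Let $q_0\in(\frac12,1)$, and consider a point satisfying
\begin{equation}\label{good}
q\ge q_0,\qquad\Gamma(q)\ge q_0,\qquad\Gamma'(q)\ge1,\qquad\lambda_h=-\ell'.
\end{equation}
Theorem \ref{scale}(1) gives $\kappa^2\ge[4\xi''(1)(1-q_0)]^{-1}$ there. If $q_0=q_0(\xi,h_0)$ is close enough to $1$, then $\kappa$ is so large that all hypotheses of Theorem \ref{scale} hold and $|\ell''|\le\Lambda_h/2$. We fix such a $q_0$, requiring also that $\xi''(q_0)\ge\xi''(1)/2$. Then \eqref{good} implies
\begin{equation}\label{goodthen}
\Lambda_h+\ell''\asymp\kappa^4,\qquad m\asymp\av C_h\asymp\kappa,\qquad\chi\asymp\kappa^2(1-\Gamma).
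\end{equation}
We now rule out the three ways in which the assertion about the support could fail.

\subsubsection{Case I: a gap begins in $[q_0,1]$}
Lemma \ref{opt}(1) would give a point satisfying \eqref{good} with $\Lambda_h+\ell''\le0$. This contradicts \eqref{goodthen}.

\subsubsection{Case II: the support stays away from $1$}
By \eqref{lower} and minimality,
\[
\frac\beta2\int_0^1(1-q)\xi''(q)\alpha(q)\,dq\le\cP(\mu)\le\cP(\delta_1)\le h_0+\sqrt T+\log2 .
\]
As $\alpha$ is nondecreasing, this gives
\begin{equation}\label{apriori}
\beta\,\mu([0,q])\,(1-q)^2\le K\qquad(\tfrac12\le q\le1).
\end{equation}
Taking $q=\max\{q_\beta,\frac12\}$ shows that $q_\beta\to1$ as $\beta\to\infty$, uniformly in $|h|\le h_0$.

\subsubsection{Case III: a long gap ends close to $1$}
By the first two cases, for large $\beta$ we have $\supp\mu\cap[q_0,1]=[b,q_\beta]$ for some $b\le q_\beta$. We show that $1-b\ge c$.

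Let $t=\xi'(b)$. Then $m(t)=\beta\mu([0,q_0))\le K$ by \eqref{apriori}. For $s<t$, Duhamel's formula and $|B|\le1$ give
\[
\Phi(s,x')\le\Phi(t,x)+|x-x'|+\sqrt t+\tfrac12m(t)t .
\]
Jensen's inequality in \eqref{dens} now shows that $\rho^h(t,x)\ge c$ for $0\le x\le1$. By Theorem \ref{crit} at the point $b$,
\[
\int_0^1C^2\,dx\le K\chi(t)\le K,\qquad\int_0^1(1-B^2)\,dx\le K(1-\Gamma(b))=K(1-b).
\]
Let $x_0$ be the largest $x\in[0,1]$ with $B(t,x)\le\frac12$. Either $x_0=1$, or $\frac14=(\int_0^{x_0}C\,dx)^2\le Kx_0$. In both cases $x_0\ge c$. Since $\frac34x_0\le K(1-b)$, we obtain $1-b\ge c$.

Hence $b\le q_*$ for some $q_*=q_*(\xi,h_0)\in(q_0,1)$. By Case II, $q_\beta>q_*$ for large $\beta$. This proves the assertion about the support.

\subsubsection{The power laws}
By Lemma \ref{opt}(2), $\alpha$ is smooth on $(q_*,q_\beta)$, and every $q\in(q_*,q_\beta]$ satisfies \eqref{good}. At such a point $\Gamma(q)=q$ and $\chi=1/\xi''(q)\asymp1/\xi''(1)$. So \eqref{goodthen} gives
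\[
\kappa^2\asymp\frac1{\xi''(1)(1-q)},\qquad\beta\alpha(q)=m\asymp\kappa,
\]
and, for $q<q_\beta$,
\[
\beta\alpha'(q)=\xi''(q)\,\frac{\Lambda_h+\ell''}{2\av C_h}\asymp\xi''(1)\kappa^3 .
\]
This is \eqref{laws}. Since $\alpha=1$ on $(q_\beta,1]$, at $t=\xi'(q_\beta)$ we have $\Phi(t,x)=\beta^{-1}\log\cosh\beta x+\text{const}$. Thus $\kappa=\beta$ there, which proves the first part of \eqref{edge}.

\subsubsection{The atom}
At $t=\xi'(q_\beta)$ we have $z=\beta B$, $C=\beta(1-B^2)$ and $m=\beta\bar\alpha$, where $\bar\alpha=1-\mu(\{q_\beta\})$. Let $\tau=\av{B^2}_0$. By Theorem \ref{scale}(2) and $\lambda_h=-\ell'$,
\[
4\tau-2\bar\alpha(1-\tau)=\lambda_0/\beta^2=o(1),\qquad\text{so}\qquad\tau=\frac{\bar\alpha}{2+\bar\alpha}+o(1).
\]
Integration by parts against $C^2\rho^0$ gives $\av C_0=\av{(4z+N-mB)B}_0$. Hence, by \eqref{forw},
\[
(4-\bar\alpha)\tau\le1-\tau\le4\tau+\frac{\av{|x|}_0}{\beta t}=4\tau+o(1).
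\]
Every limit point $a\in[0,1]$ of $\bar\alpha$ therefore satisfies $\frac15\le\frac a{2+a}\le\frac1{5-a}$, that is, $\frac12\le a\le2-\sqrt2$. This completes the proof. \qed

\subsection{Proofs of Theorem \ref{all} and Corollary \ref{zero}}

\begin{proof}[Proof of Theorem \ref{all}]
We first claim that, for $q\in(0,1)$,
\begin{equation}\label{cross}
\Gamma'(q)\ge1\ \text{ and }\ \lambda_0=-\ell'\qquad\Longrightarrow\qquad\Lambda_0+\ell''\ge\tfrac12\Lambda_0>0 .
\end{equation}
We know that $\Lambda_0>0$ by Theorem \ref{scale}(1). Also
\[
\ell'(t)=\frac{\xi'''}{(\xi'')^2}=-\Big(\frac1{\xi''}\Big)'(q),\qquad\ell''(t)=\frac{\xi''''}{(\xi'')^3}-2\ell'(t)^2 .
\]
Under (a) we have $\ell''\ge0$, and the claim follows. Under (b), the bounds $\kappa^2\ge\chi\ge1/\xi''$ give $|\lambda_0|=\ell'\le\varepsilon\kappa^2$ and $\ell''\ge-2\varepsilon^2\kappa^4$. For $\varepsilon\le\varepsilon_0$ we have $\Lambda_0\gtrsim\kappa^4$, by Theorem \ref{scale}(1) if $\kappa^2t<1$ and by Theorem \ref{scale}(3) otherwise. So \eqref{cross} holds when $\varepsilon$ is a small absolute constant.

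By \eqref{cross} and Lemma \ref{opt}(1) there are no gaps. Since $0\in\supp\mu_\beta$, the support is $[0,q_\beta]$.

If $q_\beta=0$, then $\kappa(0)=\beta$, and $\Gamma'(0)\le1$ says that $\beta^2\xi''(0)\le1$. Suppose from now on that $q_\beta>0$. Then $\xi''(0)\kappa(0)^2=\Gamma'(0)=1$. From $LC=-mC^2$, $C(T,\cdot)=\beta(1-B(T,\cdot)^2)$ and $\Gamma(1)=\int_0^T\chi\,dt$ we get
\[
\kappa(0)=\beta(1-\Gamma(1))+\int_0^Tm\chi\,dt=\beta-\int_0^T(\beta-m)\chi\,dt<\beta .
\]
Thus $\beta^2\xi''(0)>1$, and the critical temperature is identified.

The density is smooth and positive by Lemma \ref{opt}(2) and \eqref{cross}. Letting $t\downarrow0$ in \eqref{quot} and using $C_x(0,0)=0$ gives $\beta\mu_\beta(\{0\})=\ell'(0)/(2\kappa(0))$, which is the stated value.

Finally, suppose that $q_\beta$ is not an atom. Then $m=\beta$ on the closed interval $[\xi'(q_\beta),T]$. At its left end, $\log\chi+\ell$ and its derivative vanish by Lemma \ref{opt}(2), and its second derivative from the right is positive by \eqref{cross}. So $\Gamma'>1$ just to the right of $q_\beta$. Since $\Gamma(1)<1$, we have $\Gamma'<1$ at some later point. Hence $\Gamma'$ has a local maximum larger than $1$ in $(q_\beta,1)$, contradicting \eqref{der} and \eqref{cross}.
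\end{proof}

\begin{proof}[Proof of Corollary \ref{zero}]
We have $q_\beta\to1$, and $\beta\alpha(q)\to\gamma(q)$ at all continuity points $q\in(0,1)$ of $\gamma$. The bounds that \eqref{laws} gives for $\beta\alpha$ and for its increments pass to the limit. This proves the first two assertions.

Now assume the hypotheses of Theorem \ref{all}. Let $J\subset(0,1)$ be a compact interval, so that $J\subset(0,q_\beta)$ for large $\beta$. For $q\in J$, parts (1) and (2) of Theorem \ref{scale} give
\[
\frac1{\xi''(q)}\le\kappa^2\lesssim\max\Big\{\frac1t,\frac1{\xi''(q)(1-q)}\Big\}.
\]
By Lemma \ref{opt}(2) and \eqref{cross}, $m'\ge\Lambda_0/(4\kappa)$. Theorem \ref{scale}(1) then bounds $\beta\alpha'$ below on $J$ by a positive constant independent of $\beta$. Hence $\gamma$ is strictly increasing.
\end{proof}

\subsection{Proofs of Theorems \ref{convex} and \ref{scale}}\label{keyproofs}

Fix $t>0$. In this subsection, primes denote $x$-derivatives and $\av\cdot=\av\cdot_0$. Signs and monotonicity of functions refer to the half-line $x\ge0$. The density of $\av\cdot$ is proportional to the even function
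\begin{equation}\label{weight}
w(x)=\frac{C(t,x)^2\rho^0(t,x)}{\kappa^2\rho^0(t,0)},\qquad-\frac{w'}w=4z+N-mB=3z+A .
\end{equation}
By Lemma \ref{shape}, $w$ has Gaussian tails, while $z,k,N$ and their derivatives grow at most linearly. This justifies the integrations by parts below. For odd $F$ and even $f$, put
\[
\cD F=(3z+A)F-F',\qquad\cK f(x)=\frac1{w(x)}\int_x^\infty(f-\av f)\,w .
\]
With $\Cov$ denoting covariance under $\av\cdot$, we have
\begin{equation}\label{ibp}
\av{\cD F}=0,\qquad\Cov(\cD F,g)=\av{Fg'},\qquad\cK\cD F=F,\qquad\Cov(f,g)=\av{g'\cK f}.
\end{equation}
If $f$ is nondecreasing, then $\cK f\ge0$. In particular, two even nondecreasing functions have nonnegative covariance. We also need the following inequality, whose proof is given in \S\ref{lemproofs}.

\begin{lemma}\label{cov}
The function $R=N^2-N'$ is nondecreasing, and $\Cov(z^2,R)\ge\frac13\av{z^2N^2}$.
\end{lemma}

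\begin{proof}[Proof of Theorem \ref{convex}]
Define the even functions
\[
\zeta=2(z^2+zA-j),\qquad H=\tfrac12(A^2-N'),\qquad\Psi=\tfrac12(z^2+M)-j .
\]
Using $z'=M+j$, $M'=-2zM$ and $A'=N'+j$, we find
\begin{align*}
\varphi'&=12zM+8zj,&\zeta'&=4z(M+j)+2(zA)'-2j',\\
H'&=Aj+AN'-\tfrac12N'',&\Psi'&=zj-j' .
\end{align*}
By Lemma \ref{shape} all four are nonnegative, and $\Psi'\le3zj$. The same rules give the pointwise identities
\begin{align}
\cD(2z)&=\varphi+\zeta,\label{i1}\\
\cD(A-3z)&=2(H-\Psi-\varphi),\label{i2}\\
Q+\cD(6zM+2zj)&=\varphi^2+\tfrac12(A-3z)\varphi'+2z\Psi'+2j^2-2zAj.\label{i3}
\end{align}
Indeed, both sides of \eqref{i2} equal $A^2-N'-9z^2+3M+2j$, and both sides of \eqref{i3} equal
\[
16z^4-34z^2M+4M^2-10z^2j+2j^2-2zj'+A(6zM+2zj).
\]
Average \eqref{i3}. By \eqref{ibp}--\eqref{i2}, the second term on the right contributes $\Cov(\varphi,H-\Psi-\varphi)$, and the third contributes $\Cov(\varphi+\zeta,\Psi)$. Hence
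\begin{equation}\label{ident}
\Lambda_0=\Cov(\varphi,H)+\Cov(\zeta,\Psi)+2\av{j^2}-2\av{zAj}.
\end{equation}
This is a rearrangement of the covariance identity of \cite{L}. Our task is to absorb the last term.

Let $D=\cK\zeta$, so that $\cK\varphi=2z-D\ge0$ by \eqref{i1}. Since $A\ge N$, we have $H'\ge Aj+\frac12R'$. Since $-M$ is nondecreasing, $\Cov(\varphi,R)\ge4\Cov(z^2,R)$. Lemma \ref{cov} therefore gives
\[
\Cov(\varphi,H)=\av{H'\cK\varphi}\ge\av{(2z-D)Aj}+\tfrac23\av{z^2N^2}.
\]
Insert this in \eqref{ident}, drop $\Cov(\zeta,\Psi)\ge0$, and write $A=k+N$:
\begin{equation}\label{mid}
\Lambda_0\ge2\av{j^2}-\av{Dkj}-\av{DNj}+\tfrac23\av{z^2N^2}.
\end{equation}

For the term $\av{DNj}$ we use $D\le2z$. For $\av{Dkj}$ we use a second bound on $D$. By \eqref{i2},
\[
z+\tfrac13A-D=\cK\varphi+\tfrac13(A-3z)=\tfrac13\cK(\varphi+2H-2\Psi)\ge0,
\]
because $\varphi'-2\Psi'\ge8zj-6zj\ge0$. Next, $\av{\cD(kj)}=0$, $k'=j$ and $j'\le zj$ imply
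\[
\av{j^2}=\av{(3z+A)kj-kj'}\ge\av{(2z+A)kj}.
\]
Consequently $\av{Dkj}\le\av{(z+\frac13A)kj}\le\frac12\av{j^2}-\frac16\av{jkA}$. Now \eqref{mid} yields
\[
\Lambda_0\ge\big\langle\tfrac32j^2-2zNj+\tfrac23z^2N^2+\tfrac16jkA\big\rangle=\tfrac16\big\langle(3j-2zN)^2+jkA\big\rangle.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{scale}]
We begin with pointwise bounds. Let $v=C/\kappa$ and $y=z'(0)=m\kappa+j(0)$. Since $v'=-2zv$, we have $v\le1$. By \eqref{back}, $j/v$ is nondecreasing and $j\sqrt v$ is nonincreasing. Thus
\begin{equation}\label{jb}
j(0)v\le j\le j(0)v^{-1/2},\qquad yv\le z'\le yv^{-1/2}.
\end{equation}
It follows that $(z^2)'\le2yzv^{-1/2}=2y(v^{-1/2})'$, and so $z^2\le2yv^{-1/2}$.

As $x$ goes from $0$ to $\infty$, $B$ increases from $0$ to $1$ by \eqref{lower}, and $C$ decreases to $0$. In the variable $B$ we have $dC/dB=-2z$, and $dz/dB=m+j/C$ is nondecreasing. Hence $z/B$ is nondecreasing, with initial value $y/\kappa$. The ratio $C/(1-B^2)$ is the average of $z/B$ over $[B,1]$ for the weight $2B\,dB$. It is therefore nondecreasing and at least $y/\kappa$. This gives
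\[
v\ge1-B^2,\qquad y\le\kappa^2 .
\]
In the other direction, $-d(v^{5/4})/dB=\frac52zv^{1/4}/\kappa\le4\sqrt y/\kappa$, so $v^{5/4}\le4(1-B)\sqrt y/\kappa$. Taking $x=0$ gives $y\ge\kappa^2/16$. Since $B'=\kappa v$, we conclude that
\begin{equation}\label{pb}
\begin{gathered}
y\asymp\kappa^2,\qquad m\le\kappa,\qquad\tanh\kappa x\le B\le\kappa x,\\
v^{5/4}\le4(1-B)\le8e^{-2\kappa x},\qquad|\varphi|+z^2\lesssim\kappa^2/v,\qquad|Q|\lesssim\kappa^4/v .
\end{gathered}
\end{equation}
For $0\le x\le1/(2\kappa)$ we have $v\ge\frac34$, so \eqref{jb} gives
\begin{equation}\label{core}
j\asymp j(0),\qquad k\asymp j(0)x,\qquad z\asymp\kappa^2x .
\end{equation}
By \eqref{weight} and Lemma \ref{shape}, $3z+x/t\le-w'/w\le4z+x/t$. Hence
\begin{equation}\label{wb}
v^2e^{-x^2/2t}\le w\le v^{3/2}e^{-x^2/2t}.
\end{equation}
Let $d=\min\{1/\kappa,\sqrt t\}$ and $I=[d/4,d/2]$. By \eqref{pb} and \eqref{wb}, $\int w\asymp d$ and $\av{\mathbf 1_I}\gtrsim1$.

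\smallskip
(1) We have seen that $C\le\kappa$. The bound on $\chi$ follows from $v^2\le v^{5/4}\le4(1-B^2)$. Put $s=d^2/t\le1$. On $I$, \eqref{core} and $A\ge N\ge x/t$ give $zN\gtrsim s\kappa^2$ and $kA\gtrsim sj$. So on $I$,
\[
(3j-2zN)^2+jkA\gtrsim s\big[(3j-2zN)^2+j^2\big]\gtrsim s(zN)^2\gtrsim s^3\kappa^4 .
\]
The integrand in Theorem \ref{convex} is nonnegative everywhere, so $\Lambda_0\gtrsim s^3\kappa^4$, as claimed.

\smallskip
(2) Now $d=1/\kappa$. Put $\theta=|h|/(\kappa t)\le\frac12$. By the last assertion of Lemma \ref{shape},
\[
\frac{\rho^h(t,x)}{\rho^h(t,0)}=\frac{\rho^0(t,x)}{\rho^0(t,0)}\,e^{\omega(x)},\qquad|\omega(x)|\le\theta\kappa|x|\quad(x\in\R).
\]
Thus $\av\cdot_h$ has density proportional to $we^\omega$. By \eqref{pb} and \eqref{wb}, $w/v\lesssim e^{-4\kappa|x|/5}$. Therefore
\[
\int we^\omega\asymp\int_Iwe^\omega\asymp\frac1\kappa,\qquad\int\frac wv\lesssim\frac1\kappa,\qquad\int\frac wv\,|e^\omega-1|\lesssim\frac\theta\kappa .
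\]
It follows that $\av C_h\asymp\kappa$, that $\av{|x|}\lesssim1/\kappa$, and that
\begin{equation}\label{pert}
|\av f|\lesssim1\quad\text{and}\quad|\av f_h-\av f|\lesssim\theta\qquad\text{whenever }|f|\le1/v .
\end{equation}
Applying this to $\varphi$ and $Q$ gives
\begin{equation}\label{pert2}
|\lambda_h-\lambda_0|\lesssim\theta\kappa^2,\qquad|\Lambda_h-\Lambda_0|\lesssim\theta\kappa^4,\qquad\Lambda_h\lesssim\kappa^4 .
\end{equation}

It remains to bound $\chi$ from below. For $x\ge0$ we have $(\log\rho^0)'\le m\le\kappa$, so $\rho^h(t,x)\le\rho^h(t,0)e^{3\kappa|x|/2}$ on $\R$. Also $1-B^2\le4e^{-2\kappa|x|}$. Hence $1-\Gamma\lesssim\rho^h(t,0)/\kappa$, whereas $\chi=\kappa^2\rho^h(t,0)\int we^\omega\gtrsim\kappa\rho^h(t,0)$.

\smallskip
(3) The implied constants above do not depend on $\varepsilon_0$. By \eqref{pert2}, $|\lambda_0|\lesssim\varepsilon_0\kappa^2$. By \eqref{core}, $\av{z^2}\gtrsim\kappa^2$. For small $\varepsilon_0$, the definition of $\lambda_0$ and the average of \eqref{i1} therefore give
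\[
2m\kappa\ge2\av M=4\av{z^2}-\lambda_0\gtrsim\kappa^2,\qquad\av j=\av{z^2+zA}+\tfrac12\lambda_0\gtrsim\kappa^2 .
\]
The first bound shows that $m\asymp\kappa$. By \eqref{jb} and \eqref{pert} we have $\av j\lesssim j(0)$, so the second shows that $j(0)\gtrsim\kappa^2$. Then $jkA\ge jk^2\gtrsim\kappa^4$ on $I$, and Theorem \ref{convex} gives $\Lambda_0\gtrsim\kappa^4$. After decreasing $\varepsilon_0$ once more, \eqref{pert2} yields $\Lambda_h\asymp\kappa^4$.
\end{proof}

\subsection{Proofs of Lemmas \ref{shape} and \ref{cov}}\label{lemproofs}

\begin{proof}[Proof of Lemma \ref{shape}]
We follow the maximum principle method of \cite{L}. Assume first that $\mu$ has finite support. Then $m$ is a step function, and all the equations below hold classically between its jumps.

\smallskip
\emph{Boundedness.} We claim that $|\Phi^{(r)}|\le K_rC$ for $r\ge2$, where $K_r$ depends only on $r$, $\beta$ and $T$. This is clear for $r=2$, and it holds at time $T$ for every $r$. For $r\ge3$, \eqref{ito} and induction show that $|(L+rM)\Phi^{(r)}|$ is at most a constant times $mC^2$. Since $M$ is bounded, the Feynman--Kac formula gives
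\[
|\Phi^{(r)}(t,x)|\le K_r\,\E\Big[C(T,X_T)+\int_t^TmC^2(s,X_s)\,ds\,\Big|\,X_t=x\Big]=K_rC(t,x).
\]
So $z$ and its $x$-derivatives are bounded.

In \eqref{dens}, write $Y_s=h+(x-h)s/t+Y^0_s$, with $Y^0$ a bridge from $0$ to $0$. Then
\[
N^h-\frac{x-h}t=-\partial_x\log\E\exp\Big(-\int_{[0,t)}\Phi(s,Y_s)\,dm(s)\Big).
\]
The $x$-derivatives of the exponent are bounded. Hence the right side and all its $x$-derivatives are bounded, uniformly in $\mu$ and $t$.

We may thus apply the maximum principle below: in each case the solution and the potential are bounded, and the drift is Lipschitz. For even functions we apply it on $\R$. For odd functions we apply it on $x\ge0$, with boundary value zero.

\smallskip
\emph{Proof of \eqref{back}.} Let $\tilde L=L-2z\partial_x$. Starting from $L\log C=-M-2z^2$ and $LM=-M^2$, and using $(Lf)_x=Lf_x+Mf_x$, we obtain
\[
\tilde Lz=-2zM,\qquad\tilde Lj=(M+2j)j,\qquad\tilde Lj_x=(2M+6j)j_x-2zMj .
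\]
Hence the odd function $S_a=j_x+azj$ satisfies
\begin{equation}\label{Sa}
\tilde LS_a-\big[(2+a)M+(6+a)j\big]S_a=-zj\big[(1+a)(2+a)M+a(4+a)j\big].
\end{equation}
We run time backward. At time $T$ we have $j=\delta C$ and $S_a=(a-2)\delta zC$, with $\delta=\beta-m(T)\ge0$. When $m$ drops by $\delta$, the functions $j$ and $S_a$ change by $\delta C$ and $(a-2)\delta zC$.

The equation for $j$ now shows that $j\ge0$ at all times. Hence $k\ge0$ and $z=k+mB\ge k$ for $x\ge0$. On this half-line, the right side of \eqref{Sa} is nonpositive for $a=2$, and equals $3zj^2\ge0$ for $a=-1$. So $S_2\ge0$ and $S_{-1}\le0$ at all times, which completes the proof of \eqref{back}.

\smallskip
\emph{Proof of \eqref{forw}.} We run time forward. Up to the first jump of $m$ at a positive time, $N^h=(x-h)/t$. When $m$ jumps by $\delta$, the function $N^h$ increases by $\delta B$. Between jumps, $\rho^he^{-m\Phi}$ solves the heat equation, so
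\[
N^h_t=\tfrac12N^h_{xx}-N^hN^h_x .
\]
Let $V=N-x/t$ and $G=\partial_t-\frac12\partial_x^2+N\partial_x$. Then
\[
GV=-V/t,\qquad GV_x=-(N_x+1/t)V_x,\qquad GV_{xx}=-3N_xV_{xx}.
\]
The jumps of $V_x$ and $V_{xx}$ are $\delta C$ and $-2\delta zC$. Hence $V_x\ge0$ on $\R$, and $V\ge0\ge V_{xx}$ for $x\ge0$. The first equation then gives $V_t\le0$ for $x\ge0$, while $B_t=kC\ge0$ there. The function $V-mB$ does not jump and is initially nonpositive for $x\ge0$, so it stays nonpositive. This proves \eqref{forw}.

\smallskip
\emph{The field.} The difference $\Delta=N-N^h$ equals $h/t$ on the first interval and does not jump. Between jumps it solves
\[
\Delta_t-\tfrac12\Delta_{xx}+N^h\Delta_x+N_x\Delta=0 .
\]
Since $N_x\ge1/t$, the function $|h|/t$ is a supersolution. Thus $|\Delta|\le|h|/t$.

\smallskip
\emph{General measures.} Fix $q$. Take partitions of $[0,1]$ that contain $q$ and have mesh tending to zero, and move the mass of each cell $[q_i,q_{i+1})$ to $q_i$. This does not change $m(t)$. At time $t$, the functions $z$ and $N^h$ and their $x$-derivatives converge pointwise, by the continuity of $\Phi$ in $\mu$ and dominated convergence in \eqref{dens}. All the bounds pass to the limit.
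\end{proof}

\begin{proof}[Proof of Lemma \ref{cov}]
We use the notation of \S\ref{keyproofs}. By \eqref{forw}, both $N^2$ and $-N'$ are nondecreasing. Hence so is $R$, and
\begin{equation}\label{c1}
\Cov(z^2,R)\ge\Cov(z^2,N^2)=\av{z^2N^2}-\av{z^2}\av{N^2}.
\end{equation}
It suffices to prove that
\begin{equation}\label{c2}
\Cov(z^2,R)\ge\tfrac12\av{z^2}\av{N^2},
\end{equation}
since adding twice \eqref{c2} to \eqref{c1} gives the lemma.

For $x\ge0$, let $P(x)=\int_0^xw\big/\int_0^\infty w$. The derivative $dz/dP$ is a constant multiple of $(m+j/C)\cdot(C/w)$. Both factors are nonnegative and nondecreasing, by \eqref{back} and because $(\log(C/w))'=z+A$. So $z$ is a convex function of $P$ vanishing at $0$, and $z/P$ is nondecreasing. Chebyshev's association inequality for $z^2/P^2$ and $R$, under the probability measure $3P^2\,dP$, gives $\av{z^2R}\ge\av{z^2}\int3P^2R\,dP$. Therefore
\[
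\frac{\Cov(z^2,R)}{\av{z^2}}\ge\int(3P^2-1)R\,dP=\int_0^\infty(2NN'-N'')\,P(1-P^2)\,dx .
\]
Also $\frac12\av{N^2}=\int_0^\infty NN'(1-P)\,dx$. Let $\psi(u)=u(1-u)^2(1+u/2)$, whose derivative is $(1-u)-2u(1-u^2)$. Then \eqref{c2} follows once we show that
\begin{equation}\label{c3}
-\int_0^\infty NN'\,\psi'(P)\,dx\ge\int_0^\infty N''\,P(1-P^2)\,dx .
\end{equation}

Put $\eta=N/P'$. It is nondecreasing, since $N$ increases and $w$ decreases. By \eqref{weight},
\[
P'(x)=\int_x^\infty(3z+A)P'\ge N(x)(1-P(x)),
\]
so $\eta(1-P)\le1$. Consequently $0\le\eta\,\psi(P)\le P(1-P^2)$. In particular, $\eta N'\psi(P)$ vanishes at $0$ and at $\infty$. Integrating by parts, and using $\eta'N'\ge0$ and $N''\le0$, we get
\[
-\int_0^\infty\eta N'\,\frac{d}{dx}\psi(P)\,dx=\int_0^\infty(\eta'N'+\eta N'')\,\psi(P)\,dx\ge\int_0^\infty N''\,P(1-P^2)\,dx .
\]
This is \eqref{c3}.
\end{proof}

\end{document}
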